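\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
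\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\SL}{\operatorname{SL}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Ring Class Fields and Modular Isotopes beyond Zesting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that quantum invariants of closed $3$-manifolds need not be cyclotomic: every ring class field of every real quadratic field lies in the field generated by two Turaev--Viro invariants of some unitary fusion category. The proof expresses an invariant of the figure-eight knot as a sum of Stark units. As a consequence, for odd $n$ there are at least $n^{1-o(1)}$ inequivalent unitary modular categories of rank $n+3$ with the same modular data and with no non-trivial proper fusion subcategories. They are not related by zesting or by condensed fiber products with weakly integral categories. Such a pair exists already in rank $16$.
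\end{abstract}

\maketitle

\section{Introduction}

Inequivalent modular categories with the same $S$- and $T$-matrices are called \emph{modular isotopes}. The first examples \cite{MS} are twisted doubles of finite groups, of rank at least $49$; see \cite{LT} for recent examples that share further link invariants. The examples of \cite{MS} are zestings \cite{DGPRZ} of one another \cite{DKP}, and the condensed fiber product of \cite{CFP} interprets many zestings as stacking with a pointed theory followed by boson condensation. One would like to know how much of the gap between modular data and modular categories such operations account for. We show that there is a second source of isotopes, out of their reach: the class groups of real quadratic fields.

Fix an integer $n\geq 1$ and put
\[
\Delta=n(n+4),\qquad \eps=\tfrac12\big(n+2+\sqrt\Delta\big),\qquad K=\Q(\sqrt\Delta),\qquad \cO=\Z[\eps].
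\]
Let $H_n$ be the ring class field of $\cO$, so that $\Gal(H_n/K)=\Pic(\cO)$. When $\Delta$ is square-free, this is the Hilbert class field of $K$. The work of Izumi \cite{Iz} and of Radchenko and Wheeler \cite{RW} leads to a unitary near-group category $\cC_n$ with group $\Z/n$, whose center has a distinguished simple object $\Pi$ of dimension $\eps$. We prove in Theorem~\ref{thm:knot} that the figure-eight knot colored by $\Pi$ has the invariant
\[
\sJ(\Pi)=n+3+(1+\eps)\,\sigma(t_n).
\]
Here $t_n$ is a sum of $n-1$ Stark units of $K$, and $\sigma$ is an automorphism of $\Qb$ with $\sigma(\eps)=\eps^{-1}$. Our main result, Theorem~\ref{thm:main}, is that for all large $n$ there is a Dehn filling $M_n$ of this knot with
\[
\Q\big(\TV_{\cC_n}(S^3),\,\TV_{\cC_n}(M_n)\big)\supseteq H_n,\qquad\text{with equality if $n$ is odd.}
\]
The degree of $H_n\Q^{\ab}$ over the maximal cyclotomic field $\Q^{\ab}$ is $n^{1-o(1)}$. Modular data are always cyclotomic, so conjugating $\cZ(\cC_n)$ over $\Q^{\ab}$ produces at least that many isotopes. For odd $n\geq 3$, removing a pointed factor leaves isotopes of rank $n+3$ with no non-trivial proper fusion subcategories (Theorem~\ref{thm:isotopes}).

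These results belong to a line of work on fields of definition. Morrison and Snyder \cite{MoS} found fusion categories with no cyclotomic model. Davidovich, Hagge and Wang \cite{DHW} conjectured that modular categories always have one. Gannon, Schopieray and Yadav \cite[Theorem 7.2]{GSY} recently showed that the center of the $\Z/5$ Haagerup--Izumi category has no \emph{split} ribbon form over a cyclotomic field. That statement concerns the models of one category. Here the equivalence class itself is moved by $\Gal(\Qb/\Q^{\ab})$, in orbits of unbounded size, and a closed $3$-manifold detects this.

The main external input is the theorem of \cite{RW} that Stark--Shintani invariants are algebraic and satisfy a finite pentagon identity. We also need the Galois action on them predicted by Stark. Reciprocity laws of this kind appeared soon after \cite{RW}; see \cite{DiC} and the references in \cite{GRW}. We include a proof of the version we use, which involves non-maximal orders, and we do not claim it or the existence of $\cC_n$ as new. The sum $t_n$ is a finite analogue of the Andersen--Kashaev integral of the figure-eight knot \cite{AK}. Related sums occur in \cite{GRW} as traces of quantum modular cocycles, and work on Haagerup--Izumi categories and ray class fields is announced in \cite{Ev}. Our way of proving that $t_n$ generates a class field imitates the classical argument that the principal singular modulus dominates its conjugates.

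Section~\ref{sec:prelim} states the results that we quote. In Section~\ref{sec:cats} we determine the Galois action and define the categories $\cC_n$. Section~\ref{sec:knot} contains the computation for the figure-eight knot and the main theorem. In Section~\ref{sec:isotopes} we construct the isotopes and compare them with zesting, and Section~\ref{sec:discussion} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

We follow \cite{EGNO} for fusion, module and modular categories, and \cite{TV} for quantum invariants. A fusion category, with any braided or spherical structure it carries, has an essentially unique model over $\Qb\subset\C$. Applying $\tau\in\Gal(\Qb/\Q)$ to the structure constants of $\cC$ gives its \emph{conjugate} $\cC^\tau$. We write
\[
\Gamma=\Gal(\Qb/\Q^{\ab}),\qquad \Gamma_K=\Gal(\Qb/K).
\]
If $\cB$ is modular and $\tau\in\Gamma$, then $\cB$ and $\cB^\tau$ have the same modular data, because these are cyclotomic \cite[Chapter 8]{EGNO}.

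The Turaev--Viro invariant $\TV_\cC$ of a spherical fusion category equals the Reshetikhin--Turaev invariant of $\cZ(\cC)$ \cite{TV}. It satisfies $\TV_\cC(S^3)=1/\dim\cC$ and $\TV_{\cC^\tau}=\tau\circ\TV_\cC$.

\subsection{Stark--Shintani invariants}
Write $\xi'$ for the conjugate of $\xi\in K\subset\R$, and embed $K$ in $\R^2$ by $\xi\mapsto(\xi,\xi')$. Let $\eta>1$ be a totally positive unit and $I\subset K$ a lattice with $\eta I=I$. The group $G_\eta(I)=(\eta-1)^{-1}I/I$ has order $\eta+\eta^{-1}-2$. For $x\in G_\eta(I)$ set
\[
\zeta_\eta(s;I,x)=\sum_{0\neq\xi\in(x+I)/\eta^{\Z}}\sgn(\xi')\,|\xi\xi'|^{-s}.
\]
Let $g(v_1,v_2)=v_2e^{-\pi(v_1^2+v_2^2)}$ and let $I^\vee$ be the dual of $I$ under the trace form. For $y\in\R_{>0}^2$, Poisson summation gives
\begin{equation}\label{eq:theta}
\Theta(y):=\sum_{\xi\in x+I}g(y_1\xi,y_2\xi')=\frac{1}{\covol(I)\,y_1y_2}\sum_{\lambda\in I^\vee}\sin(2\pi\Tr x\lambda)\,g\Big(\frac{\lambda}{y_1},\frac{\lambda'}{y_2}\Big).
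\end{equation}
Thus $\Theta$ decays rapidly at both ends of $\R_{>0}^2/\eta^\Z$, and its integral against $(y_1y_2)^{s-1}dy$ is entire. This integral equals $\frac14\pi^{-s-1/2}\,\Gamma(\frac s2)\Gamma(\frac{s+1}2)\,\zeta_\eta(s;I,x)$. Hence $\zeta_\eta(0;I,x)=0$ and
\begin{equation}\label{eq:mellin}
\zeta_\eta'(0;I,x)=2\int_{\R_{>0}^2/\eta^\Z}\Theta(y)\,\frac{dy}{y_1y_2}.
\end{equation}

\begin{definition}
The \emph{Stark--Shintani invariant}, or \emph{Stark unit}, of $(I,x)$ is the positive real number $u_\eta(I,x)=\exp(-\zeta_\eta'(0;I,x))$.
\end{definition}

The definition gives
\begin{equation}\label{eq:homog}
u_{\eta^k}(I,x)=u_\eta(I,x)^k,\qquad u_\eta(\alpha I,\alpha x)=u_\eta(I,x)^{\sgn\alpha'}\quad(\alpha\in K^\times).
\end{equation}
Moreover, if $J\subset I$ is an $\eta$-stable sublattice, then $\eta$ permutes the cosets of $J$ in $x+I$. If the orbits have representatives $x_i+J$ and lengths $k_i$, then
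\begin{equation}\label{eq:dist}
u_\eta(I,x)=\prod_i u_{\eta^{k_i}}(J,x_i).
\end{equation}

\begin{theorem}[\cite{RW}]\label{thm:RW}
Let $G=G_\eta(I)$ and $N=|G|$. There are a non-degenerate quadratic form $\ang{\cdot}$ on $G$, with bicharacter $\ang{x;y}=\ang{x+y}/(\ang x\ang y)$, a root of unity $\mu$, a constant $C$, and functions $F^\pm\colon G\to\Qb^\times$ with the following properties. We have $F^\pm(0)=\eta^{\pm1/2}$, and $F^+(x)=F^-(x)=:F(x)$ for $x\neq0$. Furthermore,
\begin{gather}
F^+(x)F^-(-x)=\ang x^{-1},\qquad \frac1{\sqrt N}\sum_{x}\ang{x;y}F^+(x)=\frac{\mu}{F^-(y)},\label{eq:RW1}\\
\frac1{\sqrt N}\sum_x\ang{x;y}\frac{F^+(x)}{F^-(x+t)}=\frac{F^+(y+t)}{F^-(y)F^-(t)}\qquad\text{for }(y,t)\neq(0,0),\label{eq:RW2}\\
\ang{x;y}F^+(x)F^+(y)=C+\frac1{\sqrt N}\sum_z\frac{F^+(x+z)F^+(y+z)}{F^-(z)},\label{eq:RW3}\\
u_\eta(I,x)=F^+(x)/F^+(-x).\label{eq:RW4}
\end{gather}
\end{theorem}

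Algebraicity and \eqref{eq:RW1}--\eqref{eq:RW3} are Theorems 1 and 2 of \cite{RW} and the cubic equation stated after them. To compare notation, scale $I$ to $\Z w+\Z$ with $0<w'<1<w$, and let $\gamma$ be the matrix of $\eta$ in this basis. The vector $(u_1,u_2)$ of \cite{RW} corresponds to $x=(u_1w+u_2)/(\eta^{-1}-1)$. The reflection formulas of \cite[\S2]{RW} give $\overline{F(x)}=F(-x)^{-1}$, so \eqref{eq:RW4} says that $u_\eta(I,x)=|F(x)|^2$ for $x\neq0$. This is Shintani's limit formula; see \cite[\S2.3]{RW}, and \cite[Theorem 1.1]{Ko} for arbitrary orders.

For $I=\cO$ and $\eta=\eps$ we have $G\cong\Z/n$, $\ang k=(-1)^ke^{\pi ik^2/n}$ and $\mu=e^{2\pi i(n-1)/24}$. In particular $\sum_k\ang k=\sqrt n\,\mu^{-3}$.

\subsection{Near-group categories}
Let $G$ be an abelian group of order $n$ and put $d=\eps-1$, so that $d^2=n+nd=n\eps$.

\begin{definition}
An \emph{Izumi datum} consists of a non-degenerate symmetric bicharacter $\omega$ on $G$, an even function $a\colon G\to U(1)$, a function $b\colon G\to\C$ and a number $\kappa\in U(1)$ such that
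\begin{gather*}
a(x+y)\omega(x,y)=a(x)a(y),\quad \sum_x a(x)=\sqrt n\,\kappa^{-3},\quad b(0)=-\frac1d,\quad \overline{b(x)}=a(x)b(-x),\\
\sum_y\overline{\omega(x,y)}\,b(y)=\sqrt n\,\kappa\,\overline{b(x)},\qquad \sum_zb(x+z)\overline{b(z)}=\delta_{x,0}-\frac1d,\\
\sum_zb(x+z)b(y+z)\overline{b(z)}=\overline{\omega(x,y)}\,b(x)b(y)-\frac{\kappa}{d\sqrt n}.
\end{gather*}
\end{definition}

\begin{theorem}[{\cite[\S\S5--6]{Iz}, \cite{EG}}]\label{thm:Iz}
\begin{enumerate}
\item[(a)] An Izumi datum defines a unitary fusion category $\cC$ with simple objects $\alpha_g$ ($g\in G$) and $\rho$, where $\rho^2\cong\bigoplus_g\alpha_g\oplus n\rho$. These objects are endomorphisms of the Cuntz algebra on isometries $S_g\in\Hom(\alpha_g,\rho^2)$ and $T_g\in\Hom(\rho,\rho^2)$. They satisfy $\alpha_g\alpha_h=\alpha_{g+h}$, $\alpha_g\rho=\rho$ and
\begin{equation}\label{eq:6j}
\alpha_g(T_k)=\omega(g,k)T_k,\qquad T_j^*T_i^*\rho(T_l)T_k=\delta_{i+j,k}\,a(j)\,b(l-j)\,\omega(k,l).
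\end{equation}
\item[(b)] Two data define unitarily equivalent categories only if they differ by an automorphism of $G$.
\item[(c)] The center $\cZ(\cC)$ has rank $n(n+3)$. Its simple objects are: one object $z_g$ over each $\alpha_g$ and one object $\Pi_g$ over each $\alpha_g\oplus\rho$, both with twist $\omega(g,g)$; one object $Y_{g,h}=Y_{h,g}$ over each $\alpha_g\oplus\alpha_h\oplus\rho$ with $g\neq h$, with twist $\omega(g,h)$; and $n(n+3)/2$ objects over $\rho$.
\end{enumerate}
\end{theorem}

By \cite{Re}, unitary fusion categories that are equivalent are unitarily equivalent, so the word ``unitarily'' may be dropped in (b).

We have $\dim\cC=n(1+\eps)$. Put $\Pi=\Pi_0$, and let $\Ind\colon\cC\to\cZ(\cC)$ be the adjoint of the forgetful functor. By (c),
\[
A:=\Ind(\unit)=\unit\oplus\Pi\oplus\bigoplus_{h\neq0}Y_{0,h},\qquad \Ind(\alpha_g)=z_g\otimes A.
\]
Comparing twists shows that the double braiding of $z_g$ is $\omega(g,h)^2$ with $z_h$ and with $\Pi_h$, and is $\omega(g,h)$ with $Y_{0,h}$. Since $A$ is a Lagrangian algebra, its class $[A]$ is fixed by the modular representation of $\SL_2(\Z)$ \cite{KR}.

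\section{The categories $\cC_n$ and their conjugates}\label{sec:cats}

From now on we write $u=u_\eps$.

\subsection{Congruences}
Fix an odd prime $\ell$. In this subsection $|\cdot|$ is an $\ell$-adic absolute value on $\Qb$, and $\alpha\sim\beta$ means $|\alpha/\beta-1|<1$. Note that $\alpha^\ell\sim\beta^\ell$ implies $\alpha\sim\beta$.

\begin{lemma}\label{lem:degree}
Let $G$ be an abelian group of order $N$ with cyclic Sylow $\ell$-subgroup, and let $t\in G$ have order $\ell$. Suppose that $f\colon G\to\Qb$ satisfies $|f|\leq1$, and that $|\sum_x\chi(x)f(x)|\leq|\sqrt N|$ for all characters $\chi$. Then for each $x$, the reduction of $j\mapsto f(x+jt)$ is a polynomial on $\mathbb F_\ell$ of degree at most $(\ell-1)/2$.
\end{lemma}

\begin{proof}
By Fourier inversion on the part of $G$ of order prime to $\ell$, we may assume that $G=\Z/q$ with $q$ a power of $\ell$, and that $t=q/\ell$. Let $P(T)=\sum_{j<q}f(j)T^j$, let $\varpi$ be a primitive $q$-th root of unity, and put $[r]=\prod_{j=1}^r(1-\varpi^j)$. Write $P=\sum_{r<q} c_r\prod_{i<r}(T-\varpi^i)$. The $c_r$ are integral, and Newton's formula gives
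\[
c_r=\sum_{i\leq r}\frac{P(\varpi^i)}{\prod_{j\leq r,\,j\neq i}(\varpi^i-\varpi^j)}.
\]
The denominators have absolute value $|[i][r-i]|\geq|[r]|$, because Gaussian binomial coefficients are integral. Also $|[\frac{q-1}2]|^2=|[q-1]|=|q|$. Hence $|c_r|<1$ for $r<\frac{q-1}2$.

The reduction of $P$ is therefore divisible by $(T-1)^{(q-1)/2}$, and so by $(T^{q/\ell}-1)^{(\ell-1)/2}$. Modulo $T^q-1$ it is killed by $(T^{q/\ell}-1)^{(\ell+1)/2}$. That is, the differences of order $(\ell+1)/2$ in the direction $t$ reduce to zero.
\end{proof}

\begin{lemma}\label{lem:floor}
Suppose that $G_\eta(I)$ has cyclic Sylow $\ell$-subgroup and that $t\in G_\eta(I)$ has order $\ell$. Then $u_\eta(I,x+t)\sim u_\eta(I,x)$ for all $x$.
\end{lemma}

\begin{proof}
Since $\ell$ divides $N=(\eta-1)^2/\eta$, we have $F^+(0)\sim F^-(0)$. The function $w=\log|F^\pm|$ is odd by \eqref{eq:RW1}. For $t$ of order $\ell$ put
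\[
R_t(x)=F^+(x)/F^-(x+t),\qquad m(t)=\max_x\big(w(x)-w(x+t)\big)\geq0.
\]
Call $t$ \emph{good} if $m(-t)-w(t)\leq m(t)$. At least one of $\pm t$ is good. By \eqref{eq:RW2}, the normalized Fourier transform of $R_t$ is $y\mapsto R_{-t}(y+t)/F(t)$. So if $t$ is good, Lemma~\ref{lem:degree} applies to $R_t$ divided by a value of maximal size.

The numbers $m(t)$ are all zero or all positive. Suppose they are positive, and let $t$ be good. Then $w(x)-w(x+t)=m(t)$ at more than half of the points of some coset of $\Z t$. These differences sum to zero over the coset, and two of the points differ by $t$. Therefore
\begin{equation}\label{eq:good}
m(-t)>m(t)\quad\text{and}\quad m(2t)\geq2m(t)\qquad\text{for good }t.
\end{equation}
Now choose $t$ so that $m^*=m(-t)$ is maximal. By \eqref{eq:good}, $-t$ is not good, so $t$ is good and
\[
m^*\geq m(-2t)\geq w(t)-w(-t)\geq2m^*-2m(t)\geq2m^*-m(2t)\geq m^*.
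\]
Thus $m(2t)=m(-2t)$, which contradicts \eqref{eq:good} for one of $\pm2t$.

So $m(t)=w(t)=0$, and both $t$ and $-t$ are good. On a coset of $\Z t$, the reductions of $R_t(x)$ and $R_{-t}(x+t)$ are polynomials of degree at most $(\ell-1)/2$ whose product is identically $1$. Hence they are constant. The product of $R_t$ over the coset is $1$ or $\eta$, so $R_t\sim1$. Now apply \eqref{eq:RW4}.
\end{proof}

The next lemma is an analogue of the Eichler--Shimura congruence.

\begin{lemma}\label{lem:ES}
Let $\ell\nmid2\Delta$, let $I$ be an invertible $\cO$-ideal, and let $x\in G_\eps(I)$.
\begin{enumerate}
\item[(a)] If $\ell$ is inert, then $u(\ell^{-1}I,x)\sim u(I,x)^{\ell^2}$.
\item[(b)] If $\ell\cO=\fl\fl'$, then $u(\ell^{-1}I,x)\,u(I,x)^{\ell^2}\sim u(\fl^{-1}I,x)^\ell\,u(\fl'^{-1}I,x)^\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be the order of $\eps$ in $(\cO/\ell)^\times$. Write $\eta=\eps^k=1+\ell^e\beta$ with $e\geq1$ and $\beta\in\cO\setminus\ell\cO$. Since $\eta\eta'=1$, we have $\beta+\beta'\equiv0\pmod\ell$, so $\cO\otimes\Z_\ell=\Z_\ell[\beta]$.

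Consider lattices $J$ that agree with $I$ away from $\ell$. The \emph{level} of $J$ is the least $j\geq0$ with $\ell^j\beta J\subset J$, and $J$ is $\eta$-stable if $j\leq e$. If $j\geq1$, then $\ell^j\beta$ is a non-zero nilpotent operator on $J/\ell J$. In that case $J^+=J+\ell^{j-1}\beta J$ has level $j-1$ and contains $J$ with index $\ell$. The sublattices of index $\ell$ in $J$ are then $\ell J^+$ and $\ell$ lattices $L$ of level $j+1$ with $L^+=J$. If $j=0$, the sublattices of index $\ell$ have level $1$ and satisfy $L^+=J$, except for $\fl J$ and $\fl'J$ in the split case.

Let $J$ have level less than $e$, and let $z\in(\eta-1)^{-1}J$. As $L$ runs over the $\ell+1$ lattices strictly between $J$ and $\ell^{-1}J$, the sets $z+L$ cover $z+J$ exactly $\ell+1$ times, and the rest of $z+\ell^{-1}J$ once. Hence
\begin{equation}\label{eq:hecke}
\prod_Lu_\eta(L,z)=u_\eta(\ell^{-1}J,z)\,u_\eta(J,z)^\ell.
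\end{equation}

We claim that for $J$ of level $1\leq j\leq e$ and $z\in(\eta-1)^{-1}J$,
\begin{equation}\label{eq:up}
u_\eta(J^+,z)\sim u_\eta(J,z)^\ell.
\end{equation}
If $j=e$, then $\eta-1$ has rank one on $J/\ell J$. So $G_\eta(J)\cong J/(\eta-1)J$ has cyclic Sylow $\ell$-subgroup, and its subgroup of order $\ell$ is $J^+/J$. The claim follows from Lemma~\ref{lem:floor} and \eqref{eq:dist}. For $j<e$, raise \eqref{eq:hecke} to the power $\ell$ and apply the claim to the $\ell$ lattices $L\neq J^+$, which have level $j+1$. This gives $u_\eta(J^+,z)^\ell\sim u_\eta(J,z)^{\ell^2}$, and \eqref{eq:up} follows by descending induction.

Put $u_0=u(I,x)$, and $\varphi(t)=u_\eta(I,x+t)$ for $t\in\ell^{-1}I/I$. Then $\varphi$ is $\eps$-invariant, $\varphi(0)=u_0^k$, and every non-zero $\eps$-orbit has length $k$. Apply the $\ell$-th power of \eqref{eq:hecke} with $J=I$ and $z=x+t$, and use \eqref{eq:up}.

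In the inert case we get $\varphi(t)^{\ell^2}\sim u_\eta(\ell^{-1}I,x)$ for all $t$. So $\varphi(t)\sim u_0^k$, and \eqref{eq:dist} gives (a).

In the split case, for $s\in\fl^{-1}I/I$ and $t\in\fl'^{-1}I/I$, we get
\[
\varphi(s+t)^{\ell^2}\,u_\eta(\ell^{-1}I,x)\sim u_\eta(\fl^{-1}I,x+t)^\ell\,u_\eta(\fl'^{-1}I,x+s)^\ell.
\]
Hence $\varphi(s+t)\varphi(0)\sim\varphi(s)\varphi(t)$. By \eqref{eq:dist}, $P_1=u(\fl^{-1}I,x)/u_0$ is the product of $\varphi$ over the orbits of non-zero $s$, and $P_2=u(\fl'^{-1}I,x)/u_0$ is the same product for $t$. A last use of \eqref{eq:dist} gives
\[
u(\ell^{-1}I,x)\sim u_0P_1P_2\cdot(P_1P_2)^{\ell-1}u_0^{-(\ell-1)^2},
\]
which is (b).
\end{proof}

\subsection{The Galois action}
Let $X$ be the finite set of pairs $(I,x)$, with $I$ an invertible $\cO$-ideal and $x\in G_\eps(I)$, modulo multiplication by totally positive elements of $K$. Then $u$ is a function on $X$. An integral ideal $\fb$ prime to $\Delta$ acts on $X$ by $(I,x)\mapsto(\fb^{-1}I,x)$. Since $nx=0$, this action factors through the narrow ray class group $R$ of $K$ modulo $n\Delta$. For $\tau\in\Gamma_K$, let $[\tau]\in R$ be its Artin symbol and $[\tau]'$ the conjugate class.

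\begin{theorem}\label{thm:rec}
Let $y\in X$.
\begin{enumerate}
\item[(a)] We have $u(y)\in K^{\ab}$. If $\sigma\notin\Gamma_K$, then $\sigma u(y)$ lies on the unit circle.
\item[(b)] For $\tau\in\Gamma_K$ we have $\tau u(y)=\pm u([\tau]y)$.
\item[(c)] If $n$ is odd, the sign in (b) is $+$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a finite Galois extension of $\Q$ containing the values of $u$, the $n$-th roots of unity and the class field of $R$. By Chebotarev's theorem, each of its automorphisms is the Frobenius element of infinitely many primes. So the congruences of Lemma~\ref{lem:ES} yield equalities:
\begin{align}
\sigma^2u(I,x)&=u(I,m_\sigma x)&&(\sigma\notin\Gamma_K),\label{eq:inert}\\
\tau^2u(y)\cdot u([\tau][\tau]'y)&=\tau u([\tau]y)\cdot\tau u([\tau]'y)&&(\tau\in\Gamma_K).\label{eq:split}
\end{align}
Here $m_\sigma\in(\Z/n)^\times$ is the cyclotomic character.

(a) Consider the functions $(I,x)\mapsto\gamma u(I,mx)$, for $\gamma\in\Gal(\Qb/\Q)$ and $m\in(\Z/n)^\times$. The two groups act on this set, and the actions commute. By \eqref{eq:inert}, applied to all conjugates of $\sigma$, we have $\sigma^2=m_\sigma$ as operators whenever $\sigma\notin\Gamma_K$. Comparing $\sigma$ with $\sigma\tau$ gives $\sigma^{-1}\tau\sigma=m_\tau\tau^{-1}$ for $\tau\in\Gamma_K$. Thus inversion is a homomorphism on the image of $\Gamma_K$, which is therefore abelian. Taking for $\tau$ the complex conjugation $c$, we obtain $c\sigma u(I,x)=\sigma u(I,-x)=\sigma u(I,x)^{-1}$.

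(b) The values of $u$ generate an abelian extension $E\subset\R$ of $K$. View $u$ as a function $X\to\C\otimes_\Z E^\times$, and decompose it into eigenvectors of $\Gal(E/K)\times R$. Suppose that the pair of characters $(\psi,\chi)$ occurs. By \eqref{eq:split}, each $\psi(\tau)$ equals $\chi([\tau])$ or $\chi([\tau]')$. A group is not the union of two proper subgroups, so one of the alternatives holds for all $\tau$.

The class $[c]'$ is that of a principal ideal $(\alpha)$ with $\alpha\equiv1\pmod{n\Delta}$ and $\alpha'<0<\alpha$. So $u([c]'y)=u(y)^{-1}$ by \eqref{eq:homog}, and $\chi([c]')=-1\neq\psi(c)$. Hence the first alternative holds, and $\tau u(y)/u([\tau]y)$ is a root of unity in the real field $E$.

(c) We use a $2$-adic argument in the manner of \cite{RW}. For $0\neq z\in G_\eps(I)$, take $(y,t)=(z,-2z)$ in \eqref{eq:RW2} and use \eqref{eq:RW1}. This gives
\[
F(z)^2+2\sum_{\{x,-x\},\ x\neq0}\ang xF^+(z+x)F^+(z-x)=\sqrt n\,\frac{F(2z)}{F(z)^2}.
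\]
If $|F(z)|_2>1$ were maximal, the left side would be $2$-adically larger than the right side. With \eqref{eq:RW1}, this shows that all $F(z)$ are $2$-adic units. An automorphism of $\Qb$ over $K^{\ab}$ fixes $F^+(0)$ and $F(z)^2=u(I,z)/\ang z$, so it changes each $F(z)$ at most by a sign. The identity shows that it fixes $F(2z)$ modulo $4$, so all these signs are $+$. Hence the real number $\sqrt{u(I,z)}$ lies in $K^{\ab}$. Its conjugates over $K$ are then real, and those of $u(I,z)$ are positive.
\end{proof}

\subsection{The categories $\cC_n$}
Fix any $\sigma\in\Gal(\Qb/\Q)$ with $\sigma(\eps)=\eps^{-1}$. Apply Theorem~\ref{thm:RW} to $I=\cO$ and $\eta=\eps$, so that $G=\Z/n$, and put
\[
\omega(x,y)=\sigma\ang{x;y}^{-1},\quad a(x)=\sigma\ang x,\quad b(x)=\sigma\Big(\frac{F^+(x)}{\sqrt n}\Big),\quad \kappa=\frac{\sigma(\mu\sqrt n)}{\sqrt n}.
\]

\begin{lemma}\label{lem:datum}
This is an Izumi datum. If $\cC_n$ denotes its category and $\tau\in\Gamma$, then $\cC_n^\tau$ is the category of the Izumi datum $(\omega,a,\tau\circ b,\kappa)$. In particular $\cC_n^\tau$ is unitary.
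\end{lemma}

\begin{proof}
We have $b(0)=\sigma(\eps/(\eps-1))=-1/d$. By Theorem~\ref{thm:rec}(a), $|b(x)|^2=1/n$ for $x\neq0$. Hence, for all $x$,
\[
\overline{b(x)}=\sigma\big(1/(\sqrt n\,F^-(x))\big)=a(x)b(-x).
\]
The equations for $a$ follow from those for $\ang\cdot$, and the Fourier equation follows from \eqref{eq:RW1}. Given the latter, the quadratic equation is the Fourier transform of $|b(x)|^2=1/n-\delta_{x,0}/d$. Finally, \eqref{eq:RW3} gives the cubic equation up to its constant term. Setting $y=0$ and summing over $x$ shows that this term is $\frac1n\sum_xb(x)=-\kappa/(d\sqrt n)$.

Replacing $\sigma$ by $\tau\sigma$ gives the datum $(\omega,a,\tau\circ b,\kappa)$. Izumi's structure constants are fixed polynomials, with cyclotomic coefficients, in the $b(x)$ and in $d^{\pm1/2}$. A change in the sign of $d^{1/2}$ is undone by $S_g\mapsto-S_g$. This proves the second statement.
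\end{proof}

\section{Relating the Figure-Eight Knot and Class Fields}\label{sec:knot}

\subsection{The knot invariant}
For $Y\in\cZ(\cC_n)$, let $\sJ(Y)$ be the invariant of the $0$-framed figure-eight knot colored by $Y$, normalized so that the unknot gives $\dim Y$. Put
\[
t_n=\sum_{0\neq x\in G_\eps(\cO)}u(\cO,x).
\]

\begin{theorem}\label{thm:knot}
For every $n\geq1$ we have $\sJ(\Pi)=n+3+(1+\eps)\,\sigma(t_n)$. Moreover, some Dehn filling $M_n$ of the figure-eight knot satisfies $\TV_{\cC_n}(M_n)=\sJ(\Pi)/\dim\cC_n$.
\end{theorem}

\begin{proof}
The knot is fibered. Its fiber $\Sigma$ is a torus with one boundary circle, and its monodromy $\phi$ is a product of two Dehn twists of opposite handedness along curves that meet once. Let $\mathcal T$ be the trace of $\phi$ on the Reshetikhin--Turaev space of $\Sigma$ with boundary label $W=\bigoplus_g\Ind(\alpha_g)$. We compute $\mathcal T$ in two ways.

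First, $\mathcal T$ is the invariant of the mapping torus. This is the $0$-surgery on the knot, containing a $0$-framed meridian colored by $W$. If $s$ is the unnormalized $S$-matrix, the surgery formula gives $\mathcal T=(\dim\cC_n)^{-2}\sum_Y\sJ(Y)\,s_{Y,W}$. Modular invariance of $[A]$ gives $s_{Y,A}=[A:Y]\dim\cC_n$. Passing from $A$ to $W=\bigoplus_gz_g\otimes A$ multiplies this by $n$ if $Y$ centralizes all the $z_g$, and by $0$ otherwise. Only $Y=\unit$ and $Y=\Pi$ remain, so
\begin{equation}\label{eq:trace1}
\mathcal T=\frac{1+\sJ(\Pi)}{1+\eps}.
\end{equation}

Second, the space of $\Sigma$ with label $\Ind(w)$ is isomorphic, as a representation of the mapping class group, to the space of $\cC_n$-string-nets on $\Sigma$ with one boundary point labelled $w$ \cite{Ki,MSWY}. Cut $\Sigma$ into a disc along two standard arcs $\gamma_1,\gamma_2$ based at another boundary point. This identifies the string-net space with
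\[
V_w=\bigoplus_{x,y\text{ simple}}\Hom(xy,wyx).
\]
Pass from $(\gamma_1,\gamma_2)$ to the arcs $(\gamma_1,\gamma_2\gamma_1)$, or to $(\gamma_1\gamma_2,\gamma_2)$, and decompose the strands that cross the new arc into simple objects. Then $f\in\Hom(xy,wyx)$ is replaced, respectively, by
\[
D_1f=\sum_{z,\ v\colon z\to yx}w(v^*)\,f\,x(v),\qquad D_2f=\sum_{z,\ v\colon z\to xy}wy(v^*)\,f\,v.
\]
Here $v$ runs over orthonormal bases, and the terms lie in $\Hom(xz,wzx)$ and $\Hom(zy,wyz)$. Each change of arcs fixes one arc and the boundary word $\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}$, and is induced by a Dehn twist. Their product has trace $3$ on $H_1(\Sigma)$, so the two twists have opposite handedness. As $\phi$ is conjugate to $\phi^{-1}$, we conclude that $\mathcal T=\sum_g\operatorname{tr}(D_2D_1\mid V_{\alpha_g})$.

The summand $(x,y)$ contributes to the trace only if $y\subset yx$ and $x\subset xy$. This forces $x=y=\unit$ or $x=y=\rho$. The first case contributes $\delta_{g,0}$. In the second case the summand is $\Hom(\rho^2,\rho^2)$ for every $g$, with basis $S_hS_h^*$, $T_iT_j^*$. By \eqref{eq:6j}, the sum over $g$ of the diagonal blocks is
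\[
f\longmapsto\sum_{g,k,l}\overline{\omega(g,k)}\,\rho(T_l^*)T_k^*f\rho(T_k)T_l=n\sum_l\rho(T_l^*)T_0^*f\rho(T_0)T_l.
\]
This operator kills all basis vectors except the $T_0T_j^*$. For these, \eqref{eq:6j} gives the diagonal entry
\[
n\sum_{l,m}\big(T_m^*T_j^*\rho(T_0)T_l\big)\,\overline{\big(T_j^*T_m^*\rho(T_l)T_0\big)}=n\,b(j)\overline{b(-j)}=\sigma\big(\ang jF^+(j)^2\big),
\]
since only the term $l=0$, $m=-j$ survives. The entry is $\eps^{-1}$ for $j=0$ and $\sigma u(\cO,j)$ otherwise. Hence $\mathcal T=1+\eps^{-1}+\sigma(t_n)$. Together with \eqref{eq:trace1} and $(1+\eps)(1+\eps^{-1})=n+4$, this proves the formula.

For the last statement, let $e_Y$ be the standard basis of the space of the torus. The knot exterior defines the functional $e_Y\mapsto\sJ(Y)/\dim\cC_n$. Its values on the $\SL_2(\Z)$-orbit of $e_\unit$ are the invariants of the Dehn fillings. By \cite[Theorem II]{DLN}, the signed permutation matrix that describes the action of $\sigma$ on the normalized $S$-matrix lies in the image of $\SL_2(\Z)$. It sends $e_\unit$ to $\pm e_Y$, where $\dim Y=\dim\cC_n/\sigma(\dim\cC_n)=\eps$. It also fixes $[A]$, so the sign is $+$ and $Y\subset A$. Thus $Y=\Pi$.
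\end{proof}

\begin{example}
For $n=1$, the category $\cC_1$ is the Fibonacci category and the formula gives $\sJ(\Pi)=4$. This agrees with $\eps\,(1-\sqrt5)^2$, where $1-\sqrt5$ is the Jones polynomial of the knot at $e^{2\pi i/5}$. For $n=2$, the category $\cC_2$ is the even part of an $E_6$ subfactor. Here $t_2=1$ and $\sJ(\Pi)=8+\sqrt3$, which is the invariant of the knot for the spin $3$ object of $SU(2)_{10}$.
\end{example}

\subsection{The size of the Stark units}
Let $M$ be an invertible $\cO$-ideal. For $0\neq\lambda\in M$ put
\[
\nu(\lambda)=[M:\lambda\cO]=|\lambda\lambda'|\sqrt\Delta/\covol(M).
\]
A \emph{primitive class} is an orbit of $\pm\eps^\Z$ on the primitive vectors of the lattice $M$. All implied constants below are absolute, and $n\geq2$.

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item[(a)] Distinct primitive classes satisfy $\nu(\lambda_1)\nu(\lambda_2)\geq n$.
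\item[(b)] There are $O((1+T/n)\log n)$ primitive classes with $\nu\leq T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose representatives so that $\alpha=\lambda_1\lambda_2'$ satisfies $\eps^{-1}\leq|\alpha/\alpha'|\leq\eps$. They are linearly independent, so
\[
\covol(M)\leq|\alpha-\alpha'|\leq(\eps^{1/2}+\eps^{-1/2})|\alpha\alpha'|^{1/2}=\covol(M)\sqrt{\nu(\lambda_1)\nu(\lambda_2)/n}.
\]

(b) Take representatives with $1\leq|\lambda/\lambda'|<\eps^2$ and split this range dyadically. Those with $\nu\leq T$ then lie in $O(\log n)$ rectangles centered at $0$, each of area $O(T\covol(M)/n)$. If a rectangle contains two independent lattice vectors, its primitive vectors, taken in angular order, span non-overlapping triangles of area at least $\covol(M)/2$. So each rectangle contains $O(1+T/n)$ primitive vectors.
\end{proof}

Let $\Lambda(\theta)=\sum_{m\geq1}\sin(2\pi m\theta)/m^2$ and $\mathrm V=2\max\Lambda=2.029\ldots$. The number $\mathrm V$ is the hyperbolic volume of the figure-eight knot complement.

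\begin{lemma}\label{lem:size}
As $n\to\infty$, we have $\log t_n=\frac{\mathrm V}{2\pi}n+o(n)$. Moreover, $\log u(I,x)\leq\frac{\mathrm V}{4\pi}n+o(n)$ uniformly over all $(I,x)\in X$ with $I$ not principal.
\end{lemma}

\begin{proof}
Let $\Phi(r)$ be the integral of $g$ over $\{v\in\R_{>0}^2:v_1v_2\geq r\}$. This function is continuous and decreasing, with $\Phi(0)=1/(4\pi)$ and $\Phi(r)=O(e^{-\pi r})$. Split the integral \eqref{eq:mellin} at $y_1y_2=n\sqrt\Delta/\covol(I)$.

On the upper part, unfold the first series in \eqref{eq:theta}. The $\eps$-orbit of $\xi$ contributes at most $2\Phi(\nu(\xi))/\nu(\xi)$ in absolute value, where $\nu$ refers to $M=(\eps-1)^{-1}I$. By Lemma~\ref{lem:count}(b) there are $O(T\log n)$ orbits with $\nu\leq T$, primitive or not. So this part is $O(\log n)$.

On the lower part, unfold the second series. Let $\lambda$ run over the primitive classes of $M=I^\vee=I^{-1}/\sqrt\Delta$. We obtain
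\[
\zeta_\eps'(0;I,x)=4\sqrt\Delta\sum_\lambda\frac{\sgn\lambda'}{\nu(\lambda)}\sum_{m\geq1}\frac{\sin(2\pi m\Tr x\lambda)}{m^2}\,\Phi\Big(\frac{m^2\nu(\lambda)}{n\Delta}\Big)+O(\log n).
\]
By Lemma~\ref{lem:count}(b), the classes with $T\leq\nu<2T$ contribute
\[
O\big((n/T+1)\,e^{-\pi T/(n\Delta)}\log n\big).
\]
Summing over $T=2^j\sqrt n$, we see that the classes with $\nu\geq\sqrt n$ contribute $O(\sqrt n\log n)$. By Lemma~\ref{lem:count}(a), at most one class $\lambda_0$ has $\nu<\sqrt n$. Dominated convergence now gives, uniformly in $(I,x)$,
\[
\log u(I,x)=-\sgn(\lambda_0')\,\frac{n}{\pi}\cdot\frac{\Lambda(\Tr x\lambda_0)}{\nu(\lambda_0)}+o(n),
\]
where the main term is absent if there is no such class.

If $I$ is not principal, neither is $I^\vee$, so $\nu(\lambda_0)\geq2$. This gives the second claim. If $I=\cO$, then $\lambda_0=1/\sqrt\Delta$ has $\nu=1$. The group $G_\eps(\cO)$ consists of the elements $x=k(\eps-1)/n$, and $\Tr x\lambda_0=k/n$. So the largest of the $n-1$ positive terms of $t_n$ has logarithm $\frac{\mathrm V}{2\pi}n+o(n)$.
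\end{proof}

\subsection{Class fields}
We can now prove the main result.

\begin{theorem}\label{thm:main}
There is an $n_0$ such that, for all $n\geq n_0$, the field
\[
\Q\big(\TV_{\cC_n}(S^3),\TV_{\cC_n}(M_n)\big)=K(\sJ(\Pi))
\]
is an abelian extension of $K$ that contains $H_n$. It equals $H_n$ if $n$ is odd.
\end{theorem}

\begin{proof}
The number $\TV_{\cC_n}(S^3)=1/(n(1+\eps))$ generates $K$. By Theorem~\ref{thm:knot}, both fields in the statement equal $\sigma(K(t_n))$. As $K^{\ab}$ and $H_n$ are normal over $\Q$, it suffices to treat $K(t_n)$. This field is abelian over $K$ by Theorem~\ref{thm:rec}(a).

Let $\tau\in\Gamma_K$, and let the integral $\cO$-ideal $\fb$ represent $[\tau]$. If $\tau$ acts non-trivially on $H_n$, then $\fb$ is not principal. For large $n$, Theorem~\ref{thm:rec}(b) and Lemma~\ref{lem:size} give
\[
|\tau(t_n)|\leq\sum_{x\neq0}u(\fb^{-1},x)\leq\exp\Big(\frac{\mathrm V}{4\pi}n+o(n)\Big)<t_n.
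\]
Hence $H_n\subset K(t_n)$.

If $\tau$ fixes $H_n$, then $\fb=\alpha\cO$, and $u(\fb^{-1},x)=u(\cO,\sgn(\alpha')\alpha x)$ by \eqref{eq:homog}. For odd $n$, Theorem~\ref{thm:rec}(c) shows that $\tau$ permutes the terms of $t_n$. Hence $t_n\in H_n$.
\end{proof}

\begin{corollary}\label{cor:all}
\begin{enumerate}
\item[(a)] The ring class field of any real quadratic order is contained in the field generated by the Turaev--Viro invariants of two closed $3$-manifolds, for a suitable unitary fusion category.
\item[(b)] For $n\geq n_0$, the degree of $\TV_{\cC_n}(M_n)$ over $\Q^{\ab}$ is at least the number $|\Pic(\cO)^2|$ of squares in $\Pic(\cO)$, and this number is $n^{1-o(1)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The order contains a totally positive unit $\eps>1$ of trace $n+2$ with $n\geq n_0$. It then contains $\Z[\eps]$, so its ring class field lies in $H_n$.

(b) We have $K\subset\Q^{\ab}$, so the degree is at least $[H_n\Q^{\ab}:\Q^{\ab}]$. This is the order of the commutator subgroup of $\Gal(H_n/\Q)$. That subgroup is $\Pic(\cO)^2$, since conjugation inverts ideal classes. The regulator of $\cO$ is at most $\log(n+2)$, so Siegel's theorem gives $|\Pic(\cO)|=n^{1+o(1)}$. By genus theory the squares have index $n^{o(1)}$.
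\end{proof}

\begin{remark}
In the non-unitary conjugate $\cC_n^{\sigma^{-1}}$, the knot invariant is $n+3+(1+\eps^{-1})t_n$. By Lemma~\ref{lem:size} its logarithm is asymptotic to $\mathrm Vn/2\pi$, the growth rate in Kashaev's volume conjecture.
\end{remark}

\section{Modular Isotopes and Zesting}\label{sec:isotopes}

In this section $n\geq3$ is odd. The objects $z_g$ then span a non-degenerate pointed subcategory $\cP$, so that
\[
\cZ(\cC_n)\simeq\cP\boxtimes\cD_n,
\]
where the centralizer $\cD_n$ of $\cP$ is a unitary modular category of rank $n+3$.

\begin{lemma}\label{lem:simple}
Every simple object $Y\neq\unit$ of $\cD_n$ has irrational $(\dim Y)^2$, and $\cD_n$ has no non-trivial proper fusion subcategory.
\end{lemma}

\begin{proof}
Among the $z_g$ and $\Pi_g$, only $\unit$ and $\Pi$ lie in $\cD_n$. We have $(\dim\Pi)^2=(n+2)\eps-1$, and the remaining simple objects have squared dimension $(n+4)\eps$ or $n\eps$. So a fusion subcategory $\cE$ has dimension $k\eps$ if it contains $\Pi$, and $1+k\eps$ otherwise, for an integer $k\geq0$.

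Its centralizer satisfies $\dim\cE\cdot\dim\cE'=\dim\cD_n=n(n+4)\eps$. As $\eps$ is irrational, $\Pi$ cannot lie in both $\cE$ and $\cE'$. If it lies in neither, then $(1+k\eps)(1+k'\eps)=n(n+4)\eps$. This forces $k=k'=1$ and then $n=1$, which is excluded. If $\Pi$ lies in exactly one of them, the other has rational dimension and is therefore trivial.
\end{proof}

Theorem~\ref{thm:main} will give isotopes for large $n$. To reach small ranks we use the next lemma instead.

\begin{lemma}\label{lem:morita}
If $n=p$ is prime, every fusion category $\cC$ with $\cZ(\cC)\simeq\cZ(\cC_p)$ as braided categories is equivalent to $\cC_p$.
\end{lemma}

\begin{proof}
There is an invertible $\cC_p$-$\cC$-bimodule category $\cM$ \cite{ENO}. It suffices to find one that is regular as a left module.

On the $G$-invariants of $K_0(\cM)\otimes\C$, the eigenvalues of $\rho$ are $d$ and $d'$. The first has multiplicity one by the Frobenius--Perron theorem, and so does the second by Galois conjugation. Hence $G$ has two orbits on the simple objects of $\cM$, and $\rho$ acts on the span of the orbit sums with trace $p$ and determinant $-p$. The orbits are not both free. Otherwise all entries of this $2\times2$ matrix would be divisible by $p$, because $\alpha_g\rho\cong\rho\cong\rho\alpha_g$.

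The category $\cP$ has two indecomposable module categories, of ranks $p$ and $1$. Its Picard group is the orthogonal group $\{\pm1\}$ of its quadratic form \cite{ENO}, so both are invertible. Since $\cP\to\cC_p$ is a central functor, tensoring $\cM$ over $\cP$ with the module category of rank one gives another invertible $\cC_p$-$\cC$-bimodule category. This is the category $\cM^G$ of $G$-equivariant objects. Passing to it exchanges free orbits and fixed points. So the orbits in $\cM$ are not both fixed points either.

Thus the simple objects of $\cM$ are $m_g$ $(g\in G)$ and $m_*$, with
\[
\rho\,m_g=i\sum_hm_h+j\,m_*,\qquad \rho\,m_*=j\sum_hm_h+k\,m_*.
\]
The trace and determinant give $pi+k=p$ and $j^2-ik=1$. So $(i,j,k)$ is $(0,1,p)$ or $(1,1,0)$, and the ratio $r=\dim m_*/\dim m_g$ is $d$ or $p/d$, respectively. Passing to $\cM^G$ replaces $r$ by $p/r$, so we may assume that we are in the first case. Then the internal endomorphism algebra of $m_0$ is $\unit$, and $\cM$ is regular.
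\end{proof}

\begin{theorem}\label{thm:isotopes}
The categories $\cD_n^\tau$, for $\tau\in\Gamma$, are unitary modular categories of rank $n+3$ with the same modular data and with no non-trivial proper fusion subcategories. The number of braided equivalence classes among them is at least
\begin{enumerate}
\item[(a)] $|\Pic(\cO)^2|=n^{1-o(1)}$, if $n\geq n_0$;
\item[(b)] $|\Cl^+(K)^2|$, if $n$ is prime and $n+4$ is square-free. Here $\Cl^+(K)$ is the narrow class group.
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement follows from Lemmas~\ref{lem:datum} and~\ref{lem:simple}. Suppose that $\cD_n^\tau\simeq\cD_n$ with $\tau\in\Gamma$. Since $\cP^\tau\simeq\cP$, we get a braided equivalence $\cZ(\cC_n^\tau)\simeq\cZ(\cC_n)$. It is a ribbon equivalence, because all dimensions on both sides are positive. So $\tau$ fixes $\TV_{\cC_n}(M_n)$, and (a) follows from Corollary~\ref{cor:all}(b).

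For (b), by the commutator argument of Corollary~\ref{cor:all}(b), it suffices to show that $\tau$ fixes the narrow Hilbert class field. This field is normal over $\Q$, so we may treat $\tau_1=\sigma^{-1}\tau\sigma\in\Gamma$ instead. By Lemma~\ref{lem:morita}, $\cC_n^\tau\simeq\cC_n$. The only automorphisms of $\Z/n$ that preserve $\omega$ are $\pm1$. So Lemma~\ref{lem:datum} and Theorem~\ref{thm:Iz}(b) give $\tau b(x)=b(\pm x)$. Hence
\begin{equation}\label{eq:fix}
\tau_1u(y_0)=u(y_0)^{\pm1},\qquad y_0=\big(\cO,(\eps-1)^{-1}\big).
\end{equation}

Here $\cO$ is the maximal order and $\fn=(\eps-1)$ is the ramified prime over $n$. The action of $R$ on the orbit of $y_0$ factors through the narrow ray class group $R_0$ modulo $\fn$. Let $\fc_1,\fc_2\in R_0$ be the classes of elements $\alpha\equiv1\pmod\fn$ with $\alpha<0<\alpha'$ and $\alpha'<0<\alpha$, respectively. By Lemma~\ref{lem:count}(a) the units of $\cO$ are $\pm\eps^\Z$, so $\ang{\fc_1,\fc_2}$ has order $4$.

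Put $U(r)=\log u(ry_0)$ for $r\in R_0$. By \eqref{eq:homog}, $U(r\fc_1)=U(r)=-U(r\fc_2)$. By \eqref{eq:fix} and Theorem~\ref{thm:rec}(b), we have $U(r_1)=U(1)$ for some $r_1\in\{[\tau_1],[\tau_1]\fc_2\}$. Applying $\Gamma_K$ gives $U(rr_1)=U(r)$ for all $r$.

Let $\chi$ be a character of $R_0$ with $\chi(\fc_1)=1$ and $\chi(\fc_2)=-1$. Sorting the terms of $\zeta_\eps$ by the class of the ideal they generate gives
\[
\sum_r\chi(r)U(r)=\pm4L'(0,\chi).
\]
The class $\fc_1\fc_2$ is trivial in $\Cl^+(K)$ and $\chi(\fc_1\fc_2)=-1$, so $\chi$ has finite conductor $\fn$. It is ramified at exactly one real place. Hence $L'(0,\chi)\neq0$, by the functional equation and $L(1,\bar\chi)\neq0$. It follows that $\chi(r_1)=1$. These characters generate the dual of $R_0/\ang{\fc_1}$, so $[\tau_1]\in\ang{\fc_1,\fc_2}$.

Finally, the norm $R_0\to(\Z/n)^\times$ sends $\fc_1$ and $\fc_2$ to $-1$. It sends $[\tau_1]$ to $1$, because $\tau_1$ fixes the roots of unity. So $[\tau_1]\in\ang{\fc_1\fc_2}$, which is trivial in $\Cl^+(K)$.
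\end{proof}

\begin{example}
For $n=13$, the field $\Q(\sqrt{221})$ has narrow class group $\Z/4$. So there are two inequivalent unitary modular categories of rank $16$ with the same modular data. For $n=43$, the field $\Q(\sqrt{2021})$ has class number $3$, and we obtain three isotopes of rank $46$. None of these categories has a form, split or not, over a cyclotomic field.
\end{example}

We finish by comparing these isotopes with the operations of \cite{DGPRZ,CFP}. Consider the following moves on braided fusion categories:
\begin{enumerate}
\item[(i)] take the Deligne product with a weakly integral braided fusion category;
\item[(ii)] pass to the local modules over a connected \'etale algebra that lies in a symmetric subcategory;
\item[(iii)] apply a braided zesting.
\end{enumerate}
The condensed fiber product with a weakly integral modular category is a move (i) followed by a move (ii). The same holds for its version over $\operatorname{Rep}(G,z)$, which is proposed in \cite[\S5]{CFP} as a generalized zesting.

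\begin{corollary}
No sequence of the moves (i)--(iii) takes $\cD_n$ to an inequivalent conjugate $\cD_n^\tau$ with $\tau\in\Gamma$.
\end{corollary}

\begin{proof}
We show that the moves preserve the class of categories $\cD_n\boxtimes\cW$ with $\cW$ weakly integral. This is clear for (i). A symmetric subcategory is integral, so by Lemma~\ref{lem:simple} it lies in $\cW$. Hence (ii) replaces $\cW$ by another weakly integral category.

By the same lemma, $\cD_n$ equals its adjoint subcategory, so it lies in the trivial component of every grading. A zesting changes neither that component nor the Frobenius--Perron dimension. So the result of (iii) contains the non-degenerate category $\cD_n$, which splits off as a factor with weakly integral complement.

Finally, if $\cD_n\boxtimes\cW\simeq\cD_n^\tau$, then $\cW$ is trivial by comparison of dimensions.
\end{proof}

\section{Discussion}\label{sec:discussion}

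Theorem~\ref{thm:isotopes} shows that classifying modular categories with given modular data involves class groups of real quadratic orders, even for categories without subcategories. Several questions remain open.
\begin{enumerate}
\item We have not computed $n_0$. Does Theorem~\ref{thm:main} hold for all $n$?
\item Which number fields are generated by the invariants of a modular category? Theorem~\ref{thm:main} produces generalized dihedral Galois groups. We do not know whether non-solvable groups occur.
\item All the $\cD_n^\tau$ with $\tau\in\Gamma$ are Witt equivalent to the reverse of $\cP$, so they are related by stacking and condensation once the integrality conditions in (i) and (ii) are dropped. It would be interesting to realize the action of an ideal class by an explicit construction of this kind, as the condensed fiber product does for zesting.
\end{enumerate}

\end{document}
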